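\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}\newcommand\T{\mathbb T}
\newcommand\cO{\mathcal O}\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}
\newcommand\cH{\mathcal H}\newcommand\cN{\mathcal N}\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}\newcommand\cW{\mathcal W}\newcommand\cL{\mathcal L}
\newcommand\fp{\mathfrak p}\newcommand\tH{\widetilde H}
\newcommand\sn{\mathsf n}\newcommand\sa{\mathsf a}
\newcommand\sx{\mathsf x}\newcommand\sz{\mathsf z}
\newcommand\la{\mathrm{la}}
\newcommand\mat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
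\DeclareMathOperator\Sel{Sel}\DeclareMathOperator\Sha{Sha}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\End{End}
\DeclareMathOperator\Gal{Gal}\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\GL{GL}\DeclareMathOperator\SL{SL}
\DeclareMathOperator\ES{ES}\DeclareMathOperator\es{es}
\DeclareMathOperator\pr{pr}\DeclareMathOperator\tr{tr}

\begin{document}

\title[Non-crystalline diagonal classes at every prime]{Non-crystalline diagonal classes at every prime and Selmer groups of triple products of weights $(2,1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve, and let $g,h$ be weight one cuspidal newforms with inverse characters. Suppose that all local signs of $L(E\otimes\rho_g\otimes\rho_h,s)$ are $+1$ and that its central value is nonzero. We prove that the $p$-adic Selmer group vanishes for \emph{every} prime $p$, and that the relaxed Selmer group is spanned by diagonal classes with explicit dual exponentials. In particular, the special value formula of Gatti--Guitart--Masdeu--Rotger holds without its hypothesis on the Selmer group. The classes are constructed in completed cohomology, and exist even when $g$ and $h$ are both supercuspidal at $p$.
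\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider an elliptic curve $E/\Q$ with newform $f\in S_2(N_f)$, and two newforms
\[
g\in S_1(N_g,\chi),\qquad h\in S_1(N_h,\bar\chi).
\]
Their Artin representations are defined over a number field $L$ and factor through a finite group $\Gal(H/\Q)$. Put $\rho=\rho_g\otimes\rho_h$. The sign in the functional equation of $L(E\otimes\rho,s)$ is a product of local signs $\epsilon_v$, on which we impose the same condition as \cite{GGMR}.

\begin{assumption}\label{ass}
Every local sign $\epsilon_v$ equals $+1$.
\end{assumption}

For a prime $p$ and a completion $L_p$ of $L$ above it, let $V_g,V_h$ be the realisations of $\rho_g,\rho_h$ over $L_p$, and set
\[
V_{gh}=V_g\otimes V_h,\qquad V=V_pE\otimes V_{gh}.
\]
The Bloch--Kato Selmer group $\Sel_p(\Q,V)$ is the kernel of the map
\[
\partial_p:\Sel_{(p)}(\Q,V)\longrightarrow H^1_s(\Q_p,V)=H^1(\Q_p,V)/H^1_f(\Q_p,V),
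\]
whose source is the Selmer group with no condition at $p$.

Gatti, Guitart, Masdeu and Rotger \cite{GGMR} work under the conditions
\begin{equation}\label{good}
p\nmid 2N_fN_gN_h\,a_p(f),\quad \alpha_g\ne\beta_g,\quad\alpha_h\ne\beta_h,\quad \gcd(N_f,N_g,N_h)\text{ squarefree},
\end{equation}
where $\alpha_g,\beta_g,\alpha_h,\beta_h$ are the eigenvalues of Frobenius at $p$. They assume that $L(E\otimes\rho,1)\neq0$ and, in addition, that $\Sel_p(\Q,V)=0$. Then $\partial_p$ is bijective, which singles out a non-crystalline class $\xi^{\beta\beta}$. They show that a generalized Kato class of \cite{DR} is an explicit multiple of $\xi^{\beta\beta}$, and deduce
\begin{equation}\label{formula}
\cL_p^g=\mathcal E\times\frac{\log_p(R_{\beta\alpha})}{\cL_{g_\alpha}}\times\cL_p^f\pmod{L^\times}.
\end{equation}
Here $\cL_p^g,\cL_p^f$ are the values at $(2,1,1)$ of the triple product $p$-adic $L$-functions, the second being a multiple of $\sqrt{L(E\otimes\rho,1)}$. The local point $R_{\beta\alpha}$ is a crystalline component of $\xi^{\beta\beta}$, the term $\cL_{g_\alpha}$ is a $p$-adic period of $g$, and $\mathcal E$ collects the Euler factors of the reciprocity laws of \cite{DR}.

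The vanishing of the Selmer group is a case of the Bloch--Kato conjecture, left open in \cite{GGMR}. We prove it, and we describe the non-crystalline classes as diagonal classes, with none of the conditions \eqref{good}.

\begin{theorem*}[cf.\ Theorem \ref{main}]
Suppose that Assumption \ref{ass} holds and that $L(E\otimes\rho,1)\ne0$. Let $p$ be any prime.
\begin{enumerate}
\item $\Sel_p(\Q,V)=0$. In particular, the $\rho$-part of $\Sha(E/H)[p^\infty]$ is finite.
\item $\Sel_{(p)}(\Q,V)$ has dimension $4$. It is spanned by diagonal classes whose dual exponentials are $f$-components of products of test vectors for $g$ and $h$.
\item Formula \eqref{formula} holds whenever \eqref{good} does.
\end{enumerate}
\end{theorem*}

Parts (1) and (2) allow $p=2$, arbitrary ramification of the three forms at $p$, complex multiplication, and reducible residual representations.

The closest earlier result is that of Darmon and Rotger \cite{DR}; see also \cite{BSV}. They construct four classes spanning $H^1_s(\Q_p,V)$ at a suitable good prime, and conclude that the $\rho$-part of $E(H)$ is finite. This does not control Selmer classes which are trivial at $p$. Euler systems do so when Eisenstein series replace one or both of $g,h$ \cite{Ka,KLZ}, or when a form has complex multiplication (see for instance \cite{ACR,BS}).

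The proof has two parts. The classes of \cite{DR,BSV} come from Hida families, which do not exist at a supercuspidal prime. In \S\S\ref{sec:cc}--\ref{sec:classes} we obtain classes instead from smooth vectors in the tensor product of the $p$-adic representations of $\GL_2(\Q_p)$ attached to $g$ and $h$. These vectors are Cauchy kernels $1/(x_1-x_2)$. The construction rests on the work of Pan \cite{Pan}, Colmez \cite{Co} and Dospinescu--Le Bras \cite{DLB}. We compute the dual exponential on the Tate curve, in the manner of Kato and Colmez \cite{Bour}.

In \S\ref{sec:selmer} we show that the classes lift to first order deformations of $E[p^n]$ at Taylor--Wiles primes. This takes the place of an Euler system. The deformations come from derived Hecke operators as in \cite{HV}, and their ramification is computed by the method of Flach \cite{Fl}. The main theorem is assembled in \S\ref{sec:main}, and \S\ref{sec:A5} applies it to quintic fields.

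We do not prove that the $\rho$-part of $\Sha(E/H)[p^\infty]$ is trivial for almost all $p$, and we do not remove Assumption \ref{ass}.

\section{Weight one forms in completed cohomology}\label{sec:cc}

This section recalls Pan's description of highest weight vectors, and uses it to attach to $g$ an explicit module over the Weyl algebra. Everything applies equally to $h$.

\subsection{Notation}
Write $k$ for $L_p$, which we enlarge freely, $\cO$ for its integers, and $C=\mathbb C_p\supset k$. Unadorned tensor products are over $k$. Let $S$ be a finite set of primes containing those dividing $pN_fN_gN_h$, which we also enlarge freely, and let $G_S$ be the Galois group of the maximal extension unramified outside $S\cup\{\infty\}$. Since $H^1(\Q_v,V)=0$ for $v\ne p$, we have $\Sel_{(p)}(\Q,V)=H^1(G_S,V)$. Fix an invariant differential on $E$. The dual exponential gives isomorphisms
\[
\exp^*:H^1_s(\Q_p,V)\xrightarrow{\ \sim\ }D_V:=\mathrm{Fil}^0D_{\rm dR}(V),\qquad D_V\otimes C=V_{gh}\otimes C.
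\]

Let $P=\mat**01\subset\GL_2$, with unipotent radical $N$, and put
\[
\sn=\mat0100,\qquad\bar\sn=\mat0010,\qquad\sa=\mat1000,\qquad\sz=\mat1001\quad\text{in }\mathfrak{gl}_2(\Q_p).
\]
A vector in a smooth representation $X$ of $P(\Q_v)$ is \emph{depleted at $v$} if it is fixed by $P(\Z_v)$ and killed by $U_v=\sum_{i \bmod v}\mat vi01$. By the theory of the Kirillov model, taking depleted vectors is an exact functor. It kills $X$ only if $N(\Q_v)$ acts trivially, and it gives a line when $X$ is an infinite-dimensional irreducible representation of $\GL_2(\Q_v)$. We write $X^\flat$ for the vectors depleted at every $v\in S$ for which $P(\Q_v)$ acts on $X$.

All levels $K=K^pK_p$ are neat, and maximal outside $S$. Let $Y_K$ be the open modular curve over $\Z[1/S]$, and $\bar Y_K$ its base change to $\bar\Q$. Let $\tH=\varinjlim_{K^p}\tH^1(K^p,k)$ be completed cohomology. A subscript $C$ denotes completed extension of scalars, and $G_S$ acts $C$-linearly on $\tH_C$ unless we say otherwise. At each tame level, the completed Hecke algebra $\T$ away from $S$ carries a two-dimensional pseudo-representation $(\mathrm T,\mathrm D)$ of $G_S$, and the Eichler--Shimura relation reads
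\begin{equation}\label{ESrel}
\gamma+\mathrm D(\gamma)\gamma^{-1}=\mathrm T(\gamma)\quad\text{on }\tH\qquad(\gamma\in G_S).
\end{equation}
Both $G_S$ and $\T$ act continuously, for the operator norm, on the Banach space of $K_p$-analytic vectors of a given tame level \cite{Pan2}. On its subspace where $\sz=1$, the character $\mathrm D$ has finite order.

\subsection{Highest weight vectors}
Put
\[
\cH=\{v\in\tH^{\la}:\ \sn v=\sa v=0,\ \sz v=v\}.
\]
Let $M\subset M^\dagger$ be the classical and overconvergent weight one forms over $C$, of all our levels, and let $H^1(\omega)$ be the corresponding limit of coherent cohomology groups. By Serre duality, $H^1(\omega)$ is a direct sum of distinct cuspidal representations. We twist the group actions as in \cite[Theorem 1.0.2]{Pan}. Then $\mat ab01\in P(\Q_v)$ acts on $q$-expansions by $|a|_v$ times the usual substitution, so $U_v$ is the classical operator.

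\begin{theorem}[Pan {\cite[Theorem 1.0.2 and \S5.4]{Pan}}]\label{pan}
There are a surjection $\ES:\cH_C\to M^\dagger$ and an exact sequence
\[
0\longrightarrow M^\dagger/M\xrightarrow{\ I\ }\ker\ES\longrightarrow H^1(\omega)\longrightarrow0,
\]
equivariant for $\T$, $P(\Q_p)$ and $\GL_2(\Q_v)$, $v\in S\smallsetminus\{p\}$. The Sen operator on $\cH_C$ is $\Theta=I\circ\ES$.
\end{theorem}

We need the construction of $\ES$ from \cite[\S\S4--5]{Pan}. The perfectoid modular curve carries sections $e_1,e_2$ of $\omega$, the Hodge--Tate period $x=e_2/e_1$, and a unit $t$ given by the Weil pairing. Let $\cO_\infty$ be the direct image on $\mathbb P^1$ of its structure sheaf. The covering by $U_0=\{|x|\le1\}$ and $U_\infty=\{|x|\ge1\}$ computes $H^1(\mathbb P^1,\cO_\infty)=\tH_C$ \cite{Sch}. On locally analytic sections $\Theta=\sa+x\sn$, and where $\sz=1$ one has
\begin{equation}\label{casimir}
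\Theta^2=\sa^2+\bar\sn\sn .
\end{equation}
Let $\cA\subset\cO_\infty^{\la}$ be the common kernel of $\Theta^2$ and $\sz-1$. It has no global sections, since $\sz=2\Theta$ on $\tH^0$. By \cite[Theorem 4.4.6 and \S5.1]{Pan} the sequence
\begin{equation}\label{cech}
0\to\cA(U_0)\oplus\cA(U_\infty)\to\cA(U_0\cap U_\infty)\to\tH_C^{\la}[\Theta^2,\sz-1]\to0
\end{equation}
is exact. So a coboundary $\psi$ is uniquely a difference $\psi_\infty-\psi_0$. If $\phi$ represents $v\in\cH_C$, then near $x=\infty$
\begin{equation}\label{defES}
(\sn\phi)_\infty\equiv te_2^{-1}\ES(v)\pmod{x^{-1}}.
\end{equation}
The class $I(\Phi)$ is that of the polar part $te_1^{-1}\Phi$ at $\infty$. The identity $\Theta=I\circ\ES$ expresses that $\Theta\phi$ is cohomologous to $x(\sn\phi)_\infty$.

Let $\fp\subset\T$ be the prime of $g$, at which $\mathrm T$ becomes the trace of $W=V_g^\vee$. Then $\pi_g=M[\fp]$ is the representation generated by $g$. By \eqref{ESrel} and the absolute irreducibility of $W$,
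\[
\tH[\fp]=W\otimes\Pi_g,\qquad\cH[\fp]=W\otimes\cN_g,\qquad\cN_g\subset\Pi_g^{\la}.
\]
On $\tH[\fp]^{\la}$ we have $\sz=1$ and $\Theta=0$. Hence $\ES$ takes classical values on $\cH[\fp]$, and defines a map
\[
\es:\cN_g\longrightarrow V_g\otimes\pi_g .
\]

\begin{lemma}\label{inj}
\begin{enumerate}
\item The map $\es:\cN_g^\flat\otimes C\to V_g\otimes\pi_g^\flat\cong C^2$ is injective.
\item For $v\in S\smallsetminus\{p\}$, no nonzero vector of $\cN_g$ is fixed by $\SL_2(\Q_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\fp$ kills $I(\Phi)$, then $\fp\Phi\subset M$. Since $\T$ acts semisimply on $M$, we may change $\Phi$ by a classical form so that $\fp\Phi\subset\pi_g$. We do so in both parts.

(1) Suppose $n\ne0$ is in the kernel. The plane $W\otimes n$ lies in $\ker\ES$, and $H^1(\omega)^\flat[\fp]$ has dimension at most one. So $W\otimes n$ contains some $I(\Phi)\neq0$ with $\Phi$ depleted. We may assume that the Fourier coefficient $a_1(\Phi)$ is zero. Write $\Phi=\ES(\tilde\Phi)$ with $\tilde\Phi\in\cB_C$, where $\cB\subset\cH^\flat$ is the Banach space of analytic vectors of some level. The functional $\lambda=a_1\circ\ES$ is continuous on $\cB_C$.

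The map $\T\to C$, $u\mapsto\lambda(u\tilde\Phi)=a_1(u\Phi)$, is a continuous derivation at $\fp$. It is nonzero, because a depleted eigenform with $a_1=0$ vanishes. By \cite[Theorem 2.22]{Ch} it comes from a deformation of $W$ to $C[\varepsilon]$, with class
\[
0\ne\tau\in H^1(G_S,\End W)\otimes C.
\]
Let $\varepsilon\Theta_\tau$ be the Sen operator of this deformation. We claim that $\Theta_\tau\ne0$. The linear map $\tau\mapsto\Theta_\tau$ is defined over $k$, with values in $(\End W\otimes_{\Q_p}C)^{G_{\Q_p}}$, so it is enough to treat $k$-rational $\tau$. If $\Theta_\tau=0$, inertia at $p$ acts through a finite group, by Sen's theorem. Then $\tau|_{G_H}$ is an everywhere unramified homomorphism to a $k$-vector space. The class group of $H$ is finite, so $\tau=0$. This proves the claim.

Choose a finite extension $F/k$ such that $\mathrm D(G_F)=1$ on $\cB$. The Sen operator of a continuous homomorphism from $G_F$ to the units of a Banach algebra $A$ lies in $A\widehat\otimes C$, functorially in $A$ \cite{Sen}. Apply this to the closure of $k[G_F]$ acting on the sum of $\cB$, its dual, and the universal first order deformation of $W$. We obtain elements $\sum_\sigma c_{j,\sigma}\sigma\in C[G_F]$ which converge to the Sen operator on all three. In particular $\sum_\sigma c_{j,\sigma}\sigma^{-1}\to-\Theta$ on $\cB_C$. Sum the relations \eqref{ESrel} for $\gamma\sigma$ with these coefficients, apply them to $\tilde\Phi$, and let $j\to\infty$:
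\[
\lambda(\gamma\Theta\tilde\Phi)-\lambda\big(\Theta\,\mathrm D(\gamma)\gamma^{-1}\tilde\Phi\big)=\tr(\gamma\Theta_\tau\mid W\otimes C)\qquad(\gamma\in G_S).
\]
The first term vanishes because $\gamma\Theta\tilde\Phi=\gamma I(\Phi)\in W\otimes n$. The second vanishes because $\ES\circ\Theta=0$. Since $G_S$ spans $\End W$, we get $\Theta_\tau=0$, a contradiction.

(2) Neither $\pi_g$ nor $H^1(\omega)$ has such vectors. So a fixed vector of $\cH[\fp]$ equals $I(\Phi)$ with $\fp^2\Phi=0$, and $\gamma\mapsto(\gamma-1)\Phi$ is a smooth cocycle of $\SL_2(\Q_v)$ in $\pi_g$. It is a coboundary, as $\pi_{g,v}$ is not a twist of the Steinberg representation. We may thus take $\Phi$ to be fixed, and then its $q$-expansions are constant. Since $\fp$ is not Eisenstein, $\Phi=0$.
\end{proof}

\subsection{Local models}
Let $\Omega$ be Drinfeld's upper half plane over $k$, with coordinate $z$.

\begin{proposition}\label{models}
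There are a locally analytic representation $\cW_g$ of $P(\Q_p)$ on a space of compact type, a continuous operator $\sx$ on it, and a continuous equivariant map $\iota:\cW_g\to\Pi_g^{\la}$ with image depleted outside $p$, with the following properties. The operator $\sn$ is surjective, and
\[
[\sx,\sn]=1,\qquad\sa=\sx\sn,\qquad\bar\sn\iota=-\iota\,\sx\sn\sx.
\]
If $\cS_g=\ker(\sn\mid\cW_g)$, then $\es\circ\iota:\cS_g^\flat\otimes C\to V_g\otimes\pi_g^\flat$ is bijective. Moreover:
\begin{enumerate}
\item[(a)] If $V_g|_{G_{\Q_p}}$ is reducible, then $\cW_g=\mathcal C_c^{\la}(\Q_p,J_g)$, with
\[
\mat ab01\varphi(z)=[a]\varphi\big((z-b)/a\big),\qquad \sx\varphi(z)=z\varphi(z).
\]
Here $(J_g,[\,\cdot\,])$ is a smooth two-dimensional representation of $\Q_p^\times$, and the eigenvalues of $[p]$ are roots of unity.
\item[(b)] If $V_g|_{G_{\Q_p}}$ is absolutely irreducible, then $\cW_g=H^0(\Omega,\cV_g)^*$, and $\sn,\sx$ are the transposes of $d/dz$ and $z$. Here $\cV_g$ is a direct summand, as a bundle with connection, of the structure sheaf of a finite \'etale covering of $\Omega$.
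\end{enumerate}
\end{proposition}

\begin{proof}
(a) On vectors fixed by $N(\Z_p)$, put $[p]=U_p$ and $[a]=\mat a001$ for $a\in\Z_p^\times$. Among such vectors of $\pi_g$ that are depleted outside $p$, let $J_0$ be the finite slope part for $U_p$. It is isomorphic to the Jacquet module of the principal series $\pi_{g,p}$. Hence $[p]$ has roots of unity as eigenvalues, and $\Q_p^\times$ does not act on $J_0$ by scalars: its action either has two distinct characters or is not semisimple.

The vectors of $\cH$ that are fixed by $N(\Z_p)$ and depleted outside $p$ form a union of Banach spaces on which $U_p$ is compact \cite[\S4.2]{Em}. By Riesz theory and the surjectivity of $\ES$, there is a finite-dimensional subspace $X$ with $J_0\subset\ES(X\otimes C)$. We can take it stable under $\T$, $G_S$ and $\Q_p^\times$, killed by a power of $\fp$, and with the same eigenvalues of $U_p$ as $J_0$. Let $A$ be the image of $\T\otimes k$ in $\End X$. By \eqref{ESrel} and \cite[Theorem 2.22]{Ch}, $X=A^2\otimes_AX'$, with $G_S$ acting on the first factor. Put $J_g=X'[\fp]\subset\cN_g$.

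If $\dim J_g\le1$, the dual of $X'$ is free of rank one over $A$. Then $\Q_p^\times$ acts through $A$, hence by scalars on $J_0$, which is false. So $\dim J_g\ge2$. (This is a form of the doubling argument of \cite{Wi}.)

There is a unique equivariant map $\iota$ on $\cS_g=\mathcal C_c^\infty(\Q_p,J_g)$ with $\iota(\mathbf 1_{\Z_p}v)=v$. The rule $\iota(z^j\varphi)=\bar\sn^j\iota(\varphi)/j!$ extends it to locally polynomial functions, compatibly with $P(\Q_p)$ and $\bar\sn$. For $v\in J_g$, the vectors $\bar\sn^jv/j!$ grow at most exponentially in a Banach space of analytic vectors. So $\iota$ extends continuously to the restrictions to $\Z_p$ of power series converging on a large enough disc. Translating by $P(\Q_p)$, we see that it extends continuously to $\mathcal C_c^{\la}(\Q_p,J_g)$.

Suppose that $\iota$ kills $\varphi\in\cS_g$. Then it kills every $z^j\varphi$. Polynomials are dense in the locally analytic functions on a compact disc, so it kills $\mathbf 1_\Delta\varphi$ for every disc $\Delta$. For small $\Delta$, this function is a translate of some $\mathbf 1_{\Z_p}v$. Hence $\varphi=0$. Finally $\dim\cS_g^\flat=\dim J_g\ge2$, and Lemma \ref{inj}(1) gives the remaining assertions.

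(b) Let $\Pi$ be the topologically irreducible Banach representation attached by the $p$-adic local Langlands correspondence to the appropriate twist of $V_g|_{G_{\Q_p}}$. We use three results.
\begin{itemize}
\item There is a nonzero continuous equivariant map $\Pi\to\Pi_g$. This is the local-global compatibility of \cite[\S6.3]{Pan}, with the restrictions at $p=2,3$ removed in \cite{PT}.
\item Up to a character, $\Pi^{\la}$ is isomorphic as a representation of $P(\Q_p)$ to $\Pi(V')^{\la}/\Pi(V')^{\rm sm}$. Here $V'$ is de Rham with weights $0,1$, and its Weil--Deligne representation is a twist of that of $V_g$. This is Colmez's change of weights \cite[Th\'eor\`eme 0.6]{Co}, which alters the action of the Borel subgroup only by a character.
\item Up to a character, the dual of this quotient is $H^0(\Omega,\cV_g)$, where $\cV_g$ is a multiplicity space in the functions on a covering of the Drinfeld tower modulo $p^{\Z}$. On it $d/dz$ is injective with closed image, and the cokernel is dual to two copies of a supercuspidal representation. See \cite{DLB} and \cite[Th\'eor\`eme 0.4, Proposition 0.9]{CDN}.
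\end{itemize}
Take $\cW_g=\Pi^{\la}$. Then $\sn$ is surjective, $[\sx,\sn]=1$, and $\sa=\sx\sn+c$ for a constant $c$. By \eqref{casimir}, $\sa^2+\bar\sn\sn=0$. On $\cS_g\ne0$ this gives $c=0$, and then it gives $\bar\sn=-\sx\sn\sx$. Also $\dim\cS_g^\flat=2$.

Nonzero maps $\Pi\to\Pi_g$ are injective, so by Lemma \ref{inj}(2) none is fixed by $\SL_2(\Q_v)$ for any $v\in S\smallsetminus\{p\}$. By smoothness none is fixed by $N(\Q_v)$. Hence some nonzero map $\iota$ is depleted at all these $v$, and we conclude by Lemma \ref{inj}(1).
\end{proof}

\section{Diagonal classes at an arbitrary prime}\label{sec:classes}

We keep the models of Proposition \ref{models}, but allow each map $\iota$ to be replaced by a translate under $\prod_{v\in S\smallsetminus\{p\}}\GL_2(\Q_v)$. We omit $\iota$ from the notation.

\subsection{Construction}
Say that $\Xi\in\cW_g\widehat\otimes\cW_h$ \emph{lifts} $\zeta\in\cS_g\otimes\cS_h$ if
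\begin{equation}\label{lift}
(\sn_1+\sn_2)\Xi=0,\qquad(\sx_1-\sx_2)\Xi=\zeta ,
\end{equation}
where the subscript indicates the factor on which an operator acts. Since $\sn_1\zeta=\sn_2\zeta=0$, we then have $\sn_1\sx_1\Xi=\sx_2\sn_1\Xi$ and $\sn_2\sx_2\Xi=\sx_1\sn_2\Xi$. Therefore
\[
(\bar\sn_1+\bar\sn_2)\Xi=-\sx_1\sx_2(\sn_1+\sn_2)\Xi=0,
\]
and $\mathfrak{sl}_2$ kills $\Xi$. As $\sn$ is surjective on both factors, there is $\Xi'$ with
\begin{equation}\label{prim}
\Xi=\sn_1\sn_2\Xi',\qquad\text{and then}\qquad\zeta=(\sa_1\sn_2-\sn_1\sa_2)\Xi'.
\end{equation}
Let $\cB_g$ be the Banach space of $K_p$-analytic vectors in $\Pi_g^{K^p}$, for a principal congruence subgroup $K_p$. If $K$ is small, then $\Xi'$ maps into $\cB_g\widehat\otimes\cB_h$, and $K_p$ acts on $\Xi$ by $\det$. Put $Y=Y_K$. The unit ball of the dual $\cB_g^*$ is a profinite $K_p$-module, and so defines a pro-local system on $Y$. The character $\det^{-1}$ defines the local system $k(1)$. Thus $\Xi$ is a pairing $\cB_g^*\times\cB_h^*\to k(1)$.

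The Casimir operator of $\mathfrak{sl}_2$ is a nonzero scalar on $\cB_g$, by \eqref{casimir}, whereas $\SL_2(\Q_p)$ acts trivially on $\tH^0$. Lazard's comparison with Lie algebra cohomology \cite{La} and Wigner's lemma give
\begin{equation}\label{wigner}
H^i\big(K_p,\Hom(\cB_g,\tH^0)\big)=0\quad\text{for all }i,
\end{equation}
and likewise over $C$. By the Hochschild--Serre spectral sequence,
\[
H^0(\bar Y,\cB_g^*)=0,\qquad H^1(\bar Y,\cB_g^*)=\Hom_{K_p}\big(\cB_g,\tH^1(K^p,k)\big).
\]
So the inclusion $V_g^\vee\otimes\cB_g\subset\tH$ determines a unique class $\mathbf c_g\in H^1(Y,V_g\otimes\cB_g^*)$, which has the Hecke eigenvalues of $g$. Define
\[
Z=\Xi(\mathbf c_g\cup\mathbf c_h)\in H^2(Y,V_{gh}(1)).
\]
As $\bar Y$ is affine, $Z$ has an image in $H^1(G_S,H^1(\bar Y,k(1))\otimes V_{gh})$. A Hecke and Galois equivariant map $\pr:H^1(\bar Y,k(1))\to V_pE\otimes k$ sends it to the \emph{diagonal class}
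\[
\kappa(\Xi,\pr)\in\Sel_{(p)}(\Q,V).
\]

\subsection{The explicit reciprocity law}
Through the Hodge--Tate decomposition, $\pr$ induces a functional on the space $M_2$ of weight two forms of level $K$ over $C$. These functionals factor through the $f$-component of $M_2$ and separate its points. Define $m(\zeta)\in V_{gh}\otimes M_2$ by multiplication of forms:
\[
m(v\otimes w)=\es(v)\cdot\es(w).
\]

\begin{theorem}\label{erl}
If $\Xi$ lifts $\zeta$, then $\exp^*\partial_p\kappa(\Xi,\pr)=\pm\pr(m(\zeta))$, with a sign that depends only on conventions.
\end{theorem}

\begin{proof}
Let $F/k$ be a large finite extension, over which $V_g$ and $V_h$ are trivial. Taking coordinates, we regard $\mathbf c_g$ as a class in $H^1(Y_F,\cB_g^*)$, and similarly for $\mathbf c_h$. The image of $Z$ in $H^1(G_F,H^1(\bar Y,k)\otimes C(1))$ is $\eta\log\chi_{\rm cyc}$ for a unique weight two form $\eta$. By Kato's description of $\exp^*$ as division by $\log\chi_{\rm cyc}$, we must show that $\eta=\pm m(\zeta)$. We compare their $q$-expansions at an arbitrary cusp above $x=\infty$. Every connected component has such cusps.

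\emph{Step 1: cocycles.} Let $\mathcal G=K_p\times G_F$, with $G_F$ now acting semilinearly. Scholze's comparison \cite[Chapter IV]{Sch} maps $H^i(Y_F,\cB_g^*)$ to the $\mathcal G$-hypercohomology of $\Hom(\cB_g,\check C)$, where $\check C$ is the \v Cech complex of $\cO_\infty$. The further map to $H^i(\mathcal G,\Hom(\cB_g,\cO_\infty(U_\infty)))$ is restriction to an affinoid, and the composite respects cup products.

By \eqref{cech} and the open mapping theorem, $\cB_g\to\tH$ has a bounded lift $s$ to a Banach space of analytic vectors in $\cA(U_0\cap U_\infty)$. By \eqref{wigner}, a degree one hypercohomology class is determined by the map $\cB_g\to\tH_C$ that it induces. Hence $\mathbf c_g$ maps, up to sign, to the cocycle
\[
c(\gamma)=(\gamma s-s)_\infty .
\]
Its values also lie in a single Banach space of analytic vectors. Let $c'$ be the analogous cocycle for $h$.

\emph{Step 2: Fourier coefficients.} The stabiliser of the cusp contains $N'\rtimes G_F$. Here $N'\subset N(\Z_p)$ is open, and $\sigma\in G_F$ is embedded in $\mathcal G$ as $(\mathrm{diag}(1,\chi_{\rm cyc}(\sigma)^{-1}),\sigma)$ and acts on the coefficients of $q$-expansions. The group $N'$ multiplies each monomial $q^r$ by a character of finite order. By analyticity, the exponents $r\ge0$ which occur in $c$ and $c'$ have bounded denominator. We shrink $N'$ so that it fixes these monomials and those of $\eta$.

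The coefficients of $q^r$ in $c$ and $c'$ are then cocycles $c_r,c_r'$ of $N'\rtimes G_F$, with values in $\Hom(\cB_g,C)$ and $\Hom(\cB_h,C)$. The isomorphism $\det^{-1}\cong k(1)$ is multiplication by $t^{-1}$. So the coefficient of $q^r$ in $Z$ is the finite sum
\begin{equation}\label{coef}
t^{-1}\sum_{r_1+r_2=r}\Xi(c_{r_1}\cup c'_{r_2})\in H^2(N'\rtimes G_F,C(1))=H^1\big(G_F,\Hom(N',C(1))\big).
\end{equation}

\emph{Step 3: decompletion.} Let $F_\infty=F(\mu_{p^\infty})$ and $\Gamma=\Gal(F_\infty/F)$. By Tate's theorems, the higher cohomology of $G_{F_\infty}$ in $\cO_C$ is killed by $p$. Moreover $\widehat F_\infty=F\oplus X$, and $\gamma-1$ is invertible on $X$ for a generator $\gamma$ of $\Gamma$. The norm of its inverse stays bounded as $F$ ascends the cyclotomic tower, while $\gamma$ tends to $1$ in operator norm on $\cB_g$. So for large $F$ the space $\Hom(\cB_g,X)$ has no $N'\rtimes\Gamma$-cohomology. The class of $c_r$ therefore comes from $H^1(N'\rtimes\Gamma,\Hom(\cB_g,F))$, and likewise for $c_r'$. By \cite{La}, we can compute \eqref{coef} in the cohomology of the Lie algebra of $N'\rtimes\Gamma$.

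\emph{Step 4: the cup product.} This Lie algebra has the basis $\sn$, $\mathsf d=\sz-\sa$, with $[\mathsf d,\sn]=-\sn$. Let $\lambda,\mu\in\Hom(\cB_g,F)$ be the values of $c_{r_1}$ at $\sn,\mathsf d$, and let $\lambda',\mu'$ be those of $c'_{r_2}$. The cocycle condition says $\mu\circ\sn=-\lambda\circ\sa$. By \eqref{prim}, the value of the cup product at $(\sn,\mathsf d)$ is
\[
(\lambda\otimes\mu'-\mu\otimes\lambda')(\sn_1\sn_2\Xi')=(\lambda\otimes\lambda')\big((\sa_1\sn_2-\sn_1\sa_2)\Xi'\big)=(\lambda\otimes\lambda')(\zeta).
\]
For $v\in\cS_g$, the number $\lambda(v)$ depends only on the class of $c_{r_1}$. Up to sign it is the coefficient of $q^{r_1}$ in $(\sn s(v))_\infty$. Since $x^{-1}$ has zero $q$-expansion, \eqref{defES} identifies it with that coefficient of $te_2^{-1}\ES(v)$. Hence \eqref{coef} is $\log\chi_{\rm cyc}$ times the homomorphism
\[
\mat1b01\longmapsto\pm b\cdot\big(\text{coefficient of $q^r$ in } te_2^{-2}\,m(\zeta)\big).
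\]
On the Tate curve, $t$ and $e_2/\omega_{\rm can}$ are constants, and the Kummer class of $q$ is $\mat1b01\mapsto\pm bt(\omega_{\rm can}/e_2)^2$. The Hodge--Tate map sends this class to $dq/q=\omega_{\rm can}^2$. So \eqref{coef} is also given by the last display with $\eta$ in place of $m(\zeta)$. Thus $\eta=\pm m(\zeta)$.
\end{proof}

\subsection{Existence of lifts}

\begin{proposition}\label{span}
If Assumption \ref{ass} holds and $L(E\otimes\rho,1)\ne0$, then the elements $\partial_p\kappa(\Xi,\pr)$ span $H^1_s(\Q_p,V)$.
\end{proposition}

\begin{proof}
Let $\varphi:\pi_g\otimes\pi_h\to\pi_f$ be multiplication followed by projection to the representation generated by $f$. Under our hypotheses it is nonzero, by the theorem of Harris and Kudla \cite{HK}; see also \cite[\S2]{DLR}. Choose the translates outside $p$ of the depleted vectors so that the resulting map $\varphi_p:\pi_{g,p}\otimes\pi_{h,p}\to\pi_f$ is nonzero.

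Let $\pi^0_{g}\subset\pi_{g,p}$ be the kernel of the map to the Jacquet module. It has finite codimension and is generated under $P(\Q_p)$ by the depleted vector. We claim that $\varphi_p(\pi_g^0\otimes\pi_h^0)\ne0$. Otherwise, for $v\in\pi_g^0$, the map $w\mapsto\varphi_p(v\otimes w)$ has finite rank, is $N(\Q_p)$-invariant, and is equivariant for an open subgroup. Its coordinates are smooth $N(\Q_p)$-invariant functionals on $\pi_{h,p}$, so they vanish. As $\pi_{g,p}$ is irreducible, this forces $\varphi_p=0$, proving the claim.

Suppose the proposition is false. By Theorem \ref{erl}, there is a nonzero functional $\beta$ on $V_{gh}\otimes C$ such that
\[
\Psi=(\beta\otimes\varphi)\circ(\es\otimes\es):\cS_g\otimes\cS_h\longrightarrow\pi_f
\]
kills every $\zeta$ that has a lift. This map is $P(\Q_p)$-equivariant if $\mat ab01$ acts on $\pi_f$ by $|a|^2$ times substitution. By Proposition \ref{models}, the $C$-span of $\es(\cS_g)$ contains $V_g\otimes\pi_g^0$, and likewise for $h$. So $\Psi\ne0$. We reach a contradiction in each of three cases, using that $\sx_1-\sx_2$ commutes with $\sn_1+\sn_2$.

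\emph{Both $V_g$ and $V_h$ are reducible at $p$.} Here $\cS_g\otimes\cS_h=\mathcal C_c^\infty(\Q_p^2,J_g\otimes J_h)$. A function $\zeta$ vanishing on the diagonal has the lift $\zeta/(z_1-z_2)$. Thus $\Psi$ factors through $\mathcal C_c^\infty(\Q_p,J_g\otimes J_h)$. This representation is generated by $\mathbf 1_{\Z_p}J_g\otimes J_h$, on which the eigenvalues of $\sum_i\mat pi01$ are roots of unity. On $\pi_f^{N(\Z_p)}$ the same operator is $p^{-1}$ times the classical $U_p$, so its eigenvalues have complex absolute value at most $p^{-1/2}$. Hence $\Psi=0$.

\emph{Exactly one is reducible, say $V_g$.} Then $\cW_g\widehat\otimes\cW_h=\mathcal C_c^{\la}(\Q_p,\cW_h)$. The function $1/(z_1-z)$ on any affinoid of $\Omega$ depends locally analytically on $z_1\in\Q_p$. So $\sx_1-\sx_2$ is invertible, every $\zeta$ lifts, and $\Psi=0$.

\emph{Both are irreducible.} Put $\mathcal D=H^0(\Omega,\cV_g\otimes\cV_h)$. The space $\Omega^2$ is Stein, and its diagonal is cut out by $z_1-z_2$. Restricting to the diagonal and dualising gives an exact sequence
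\[
0\longrightarrow\mathcal D^*\longrightarrow\cW_g\widehat\otimes\cW_h\xrightarrow{\ \sx_1-\sx_2\ }\cW_g\widehat\otimes\cW_h\longrightarrow0 .
\]
On $\mathcal D^*$ the operator $\sn_1+\sn_2$ is the transpose of $d/dz$. By the snake lemma, the obstruction to lifting $\zeta$ is linear in $\zeta$ and lies in the cokernel of this transpose. Now $\mathcal D$ is a direct summand of the functions on a smooth Stein curve with finitely many components. So $d/dz$ has finite-dimensional kernel and closed image \cite{GK}, and the cokernel of its transpose is finite-dimensional. Therefore $\Psi$ has finite rank. But $\pi_f$ has no nonzero finite-dimensional $P(\Q_p)$-stable subspace, so again $\Psi=0$.
\end{proof}

\section{The Selmer group of $f\otimes g\otimes h$}\label{sec:selmer}

Proposition \ref{span} forces Selmer classes to be trivial at $p$. We now show that they vanish.

\subsection{Deformations at auxiliary primes}
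Fix a nonzero diagonal class $\kappa=\kappa(\Xi,\pr)$, of level $K\supset\Gamma(N')$. Put $H'=H(\mu_{N'})$ and $T=T_pE\otimes\cO$, and choose stable lattices in $V_g$ and $V_h$. Rescale $\mathbf c_g,\mathbf c_h,\Xi$ and $\pr$ so that they are integral. The Casimir argument for \eqref{wigner} bounds the exponent of the torsion in $H^1$ of the unit ball of $\cB_g^*$. So we may assume that $\mathbf c_g$ and $\mathbf c_h$ are Hecke eigenvectors integrally.

The full Hecke algebra of level $K$ acts absolutely irreducibly on the multiplicity space of $f$ in $H^1(\bar Y,k(1))$. Hence there is an equivariant map $j:T\to H^1(\bar Y,\cO(1))$ such that $\pr\circ j$ is a scalar $\nu\ne0$, and $j\circ\pr$ is an $\cO$-linear combination of Hecke correspondences. Enlarge $S$ to contain the primes involved in it.

\begin{proposition}\label{deform}
Let $\ell\ge5$ be a prime outside $S$ that splits completely in $H'(\mu_{p^n})$. There is a class $c_\ell\in H^1(G_{S\cup\{\ell\}},\End(T/p^n))$ such that:
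\begin{enumerate}
\item $(a_\ell(f)-2)^2\,c_\ell\cup\kappa=0$ modulo $p^n$;
\item its value on a generator of tame inertia at $\ell$ is a unit times $\nu(\Frob_\ell-\Frob_\ell^{-1})$;
\item the associated self-extension of $T/p^n$ is a subquotient of a lattice in a representation that is semistable over $F$ with weights in $\{0,1\}$, where $F/\Q_p$ is finite and independent of $\ell$ and $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R=\cO/p^n$, and invert $\ell$. Let $\pi_1,\pi_2:Y_0\to Y$ be the degeneracy maps from level $K\cap\Gamma_0(\ell)$. Fix a surjection $\log:\mathbb F_\ell^\times\to\Z/p^n$. The character $\mat abcd\mapsto\log(a/d)$ of $\Gamma_0(\ell)$ defines a cyclic covering $Y_1\to Y_0$, a class $\mathfrak S\in H^1(Y_0,R)$, and a self-extension $\mathcal R$ of the constant sheaf $R$. We have an exact sequence
\begin{equation}\label{ext}
H^0(\bar Y_0,R(1))\xrightarrow{\mathfrak S}H^1(\bar Y_0,R(1))\to H^1(\bar Y_0,\mathcal R(1))\to H^1(\bar Y_0,R(1))\to0 .
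\end{equation}
The group $\SL_2(\mathbb F_\ell)$ is perfect, so $\pi_{2*}\mathfrak S=0$ on $\bar Y$. We can therefore push \eqref{ext} out by $\pr\circ\pi_{2*}$ and pull it back by $\pi_1^*\circ j$. The result is a self-extension of $T/p^n$, whose class we call $c_\ell$.

(1) The centre of $\GL_2(\Q_\ell)$ acts trivially on our curves, and on our sheaves modulo $p^n$. We use the tree of $\mathrm{PGL}_2(\Q_\ell)$, with base vertex $o$, as notation for correspondences. A finite $\GL_2(\Z_\ell)$-stable set of configurations of vertices defines a finite \'etale covering of $Y$. A sum over the set denotes the trace from this covering, and $\mathbf c(i)$ denotes the pullback of $\mathbf c$ by the degeneracy map of the vertex $i$. Let
\[
Z'=\sum_{u\sim o}\ \sum_{\substack{i,i'\sim u\\ o,i,i'\text{ distinct}}}\Xi\big(\mathbf c_g(i)\cup\mathbf c_h(i')\big).
\]
The operator $T_\ell$ acts by $2$ on $\mathbf c_g$ and $\mathbf c_h$, so the inner sum is
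\[
\Xi\big((2\mathbf c_g(u)-\mathbf c_g(o))\cup(2\mathbf c_h(u)-\mathbf c_h(o))\big)-(T_\ell Z)(u)+Z(o).
\]
Summing over $u$ and using $\ell+1=2$ in $R$, we get
\[
Z'=(4T_\ell-4-4+2-T_\ell^2+2)Z=-(T_\ell-2)^2Z .
\]
An element of $\GL_2(\Z_\ell)$ that fixes $u$ and three of its neighbours acts as a scalar on the lattice $u$ modulo $\ell$. So the stabiliser of each configuration is pro-$\ell$ modulo the centre. By base change, $\pi_1^*Z'$ is a trace from a covering of $Y_0$ on which $\mathcal R$ splits. It therefore lifts to cohomology with coefficients in $\mathcal R$. This remains true after applying the correspondence $j\circ\pr$, which is prime to $\ell$. Hence $(a_\ell(f)-2)^2\pi_1^*j\kappa$ lifts along the surjection in \eqref{ext}, which proves (1).

(2) Let $\alpha\in H^1(\bar Y,R)=H^1(Y_{\bar{\mathbb F}_\ell},R)$. Before we compose with $j$ and $\pr$, the value of the inertia cocycle on $\alpha$ is given, up to sign, by
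\[
\pi_{2*}(\mathfrak S\cup\pi_1^*\alpha)\in H^2(Y_{\Q_\ell^{\rm ur}},R)\cong H^1(Y_{\bar{\mathbb F}_\ell},R(-1)).
\]
The isomorphism is the residue map. It can be computed at the generic points of the special fibre, where it commutes with traces. Above each such point, $Y_0$ has two reduced components, on which $(\pi_1,\pi_2)$ is $(1,\mathrm{Fr})$ and $(\mathrm{Fr},1)$. On one the distinguished subgroup of order $\ell$ is multiplicative, and on the other it is \'etale. So $a/d$ restricts to the inertia groups as the cyclotomic character modulo $\ell$ and its inverse, and the two residues of $\mathfrak S$ are opposite units. The residue of our class is thus a unit times $(\mathrm{Fr}_*-\mathrm{Fr}^*)\alpha$. Since $\ell=1$ in $R$, this proves (2).

(3) The sheaf $\mathcal R$ is a quotient of the direct image of $\cO$ from $Y_1$, and $H^1$ is right exact on an affine curve. So our extension is a subquotient of $H^1(\bar Y_1,\cO(1))\oplus T^2$. The level of $Y_1$ at $p$ is $K_p$, so only finitely many inertial types at $p$ occur as $\ell$ varies. One field $F$ makes all of them semistable.
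\end{proof}

\subsection{A relation between Galois cocycles}
Let $A=\End(V_pE)\otimes k$, with Kummer dual $A^*=V_pE\otimes V_pE\otimes k$. We have
\begin{equation}\label{adjoint}
H^1_f(\Q,A)=0 .
\end{equation}
For the summands that are characters, this is the finiteness of class groups. For the trace zero part of a curve without complex multiplication, it is \cite[Theorem B]{NT}. If $E$ has complex multiplication, the remaining summand is a non-central critical twist of the representation of a weight three newform, and \cite[Theorem 14.2]{Ka} applies. All three hold for every $p$. Also, by purity of the Weil--Deligne representations of $E$,
\begin{equation}\label{generic}
H^1_f(\Q_v,A)=H^1(\Q_v,A)\quad(v\ne p),\qquad H^1_f(\Q_p,A)=H^1_g(\Q_p,A).
\end{equation}

The self-duality of $V_{gh}$ gives a pairing $V\times V\to A^*$, which we write as a product. Let $\mathcal M=H'(E[p^\infty])$. By Serre's open image theorem, or by the theory of complex multiplication, there is $\sigma\in G_S$ that is trivial on $H'(\mu_{p^\infty})$ and has no eigenvalue $\pm1$ on $V_pE$. Then $\sigma-\sigma^{-1}\in A$ is invertible, so the bilinear form
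\[
B(v,v')=\langle\sigma-\sigma^{-1},\,v\cdot v'\rangle
\]
on $V$ is non-degenerate.

\begin{proposition}\label{relation}
If $y\in H^1(G_S,V)$ is trivial at $p$, then
\[
B\big(\kappa(\gamma_1),y(\gamma_2)\big)=B\big(\kappa(\gamma_2),y(\gamma_1)\big)\qquad\text{for all }\gamma_1,\gamma_2\in G_{\mathcal M}.
\]
\end{proposition}

\begin{proof}
Choose cocycles for $\kappa$ and $y$, and vectors $y_v\in V$ with $y|_{G_{\Q_v}}=dy_v$ for $v\in S$. By \eqref{adjoint} and Poitou--Tate duality, $H^2(G_S,A^*)$ injects into the sum of the local groups, and $H^1(G_S,A^*)$ surjects onto $\bigoplus_{v\in S}H^1_s(\Q_v,A^*)$. The first fact gives a continuous cochain $\phi:G_S\to A^*$ with $d\phi=\kappa\cup y$. By the second, we may choose it so that the local cocycles
\[
\phi_v=\phi+\kappa\cup y_v\qquad(v\in S)
\]
lie in $H^1_f(\Q_v,A^*)$.

By Chebotarev's theorem, choose primes $\ell=\ell_n$ as in Proposition \ref{deform} with $\Frob_\ell\to\sigma$ in $G_S$. Put $y_\ell=(\Frob_\ell-1)^{-1}y(\Frob_\ell)$, and define $\phi_\ell$ by the same formula as $\phi_v$. It is an unramified cocycle. We have $a_\ell(f)\to\tr\sigma\ne2$. So after multiplying $\kappa,y,\phi$ by powers of $p$ independent of $n$, all these cochains are integral, and $c_\ell\cup\kappa=-d\kappa'$ for a cochain $\kappa'$ modulo $p^n$.

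Then $\kappa'\cup y-c_\ell\cup\phi$ is a $2$-cocycle of $G_{S\cup\{\ell\}}$ with values in $R(1)$. At $v\in S\cup\{\ell\}$, adding $d(\kappa'\cup y_v)$ turns it into $-c_\ell\cup\phi_v$. Its local invariants sum to zero, and the one at infinity is killed by $2$. Hence
\begin{equation}\label{sum}
2\,\mathrm{inv}_\ell(c_\ell\cup\phi_\ell)=-2\sum_{v\in S}\mathrm{inv}_v(c_\ell\cup\phi_v)\quad\text{in }\cO/p^n .
\end{equation}
Local cohomology groups with finite coefficients are finite. So along a subsequence, the restrictions of $c_{\ell_n}$ at each $v\in S$ converge to a class $c^{(v)}\in H^1(\Q_v,\End T)$. By Liu's theorem \cite{Liu}, a lattice is semistable if all its reductions are subquotients of semistable lattices with weights in a fixed interval. Proposition \ref{deform}(3) thus gives $c^{(p)}\in H^1_g(\Q_p,A)$. By \eqref{generic}, every $c^{(v)}$ lies in $H^1_f$, and is orthogonal to $\phi_v$. So the right side of \eqref{sum} tends to $0$.

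By Proposition \ref{deform}(2), the left side is a unit times $2\nu\langle\Frob_\ell-\Frob_\ell^{-1},\phi_\ell(\Frob_\ell)\rangle$. In the limit,
\[
\big\langle\sigma-\sigma^{-1},\ \phi(\sigma)+\kappa(\sigma)\cdot\sigma(\sigma-1)^{-1}y(\sigma)\big\rangle=0 .
\]
The cochain $\phi$ was chosen independently of $\sigma$, so this identity also holds for $\gamma_1\gamma_2\sigma$ and $\gamma_2\gamma_1\sigma$. These two elements act on $V$ as $\sigma$ does, and give equal values of $\kappa$ and of $y$. Finally, $d\phi=\kappa\cup y$ gives
\[
\phi(\gamma_2\gamma_1\sigma)-\phi(\gamma_1\gamma_2\sigma)=\kappa(\gamma_1)\cdot y(\gamma_2)-\kappa(\gamma_2)\cdot y(\gamma_1).
\]
Subtracting the two identities proves the proposition.
\end{proof}

\section{Special value formula in analytic rank $0$}\label{sec:main}

\begin{theorem}\label{main}
Suppose that Assumption \ref{ass} holds and that $L(E\otimes\rho,1)\ne0$. Let $p$ be any prime.
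\begin{enumerate}
\item $\Sel_p(\Q,V)=0$. For any stable lattice $T_{gh}\subset V_{gh}$, the group
\[
\Hom_{\cO[\Gal(H/\Q)]}\big(T_{gh},\ \Sha(E/H)[p^\infty]\otimes_{\Z_p}\cO\big)
\]
is finite.
\item The map $\exp^*\circ\,\partial_p$ is an isomorphism from $\Sel_{(p)}(\Q,V)$ onto the four-dimensional space $D_V$. If $\xi$ is its inverse and $\Xi$ lifts $\zeta$, then
\[
\kappa(\Xi,\pr)=\pm\,\xi\big(\pr(m(\zeta))\big).
\]
These classes span $\Sel_{(p)}(\Q,V)$.
\item If \eqref{good} holds, then so does \eqref{formula}.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{span}, there are diagonal classes $\kappa_1,\dots,\kappa_4$ whose images span $H^1_s(\Q_p,V)$. Choose $S$, $H'$ and $\sigma$ as in \S\ref{sec:selmer}, common to all four. Let $y\in\Sel_p(\Q,V)$. By global reciprocity, its restriction at $p$ is orthogonal to each $\partial_p\kappa_i$, and is therefore zero.

Suppose that $y\ne0$. The group $\Gal(\mathcal M/\Q)$ has a central element acting on $V$ by a scalar different from $1$. So restriction to $G_{\mathcal M}$ is injective on $H^1$, both for $V$ and for its quotients. In particular $y(G_{\mathcal M})\ne0$. Let $V'\subset V$ be the span of the vectors $\kappa_i(\gamma)$, for $\gamma\in G_{\mathcal M}$ with $y(\gamma)=0$. It is a subrepresentation. By Proposition \ref{relation}, $B(V',y(G_{\mathcal M}))=0$. Hence $V''=V/V'$ is nonzero.

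On $G_{\mathcal M}$, the image of $\kappa_i$ in $V''$ factors through $y$. Since $V$ is semisimple, it equals $\psi_i\circ y$ for a $\Q_p$-linear Galois equivariant map $\psi_i:V\to V''$. By injectivity of restriction, the same equality holds in $H^1(G_S,V'')$. So the images of all the $\kappa_i$ are trivial at $p$. As they span $H^1_s(\Q_p,V'')$, this group is zero.

On the other hand, $V''$ is pure of weight $-1$, so its determinant is a finite order twist of $\chi_{\rm cyc}^{\dim V''/2}$. Exactly half of its Hodge--Tate weights are therefore $0$, and $H^1_s(\Q_p,V'')\cong\mathrm{Fil}^0D_{\rm dR}(V'')$ is nonzero. This contradiction shows that $\Sel_p(\Q,V)=0$. The finiteness in (1) follows from the descent sequence for $E/H$.

Part (2) follows from (1), Proposition \ref{span} and Theorem \ref{erl}. Finally, \cite[Theorem 3.2]{GGMR} proves \eqref{formula} under Assumption \ref{ass}, the conditions \eqref{good}, and the vanishing of $\Sel_p(\Q,V)$. So (3) follows from (1).
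\end{proof}

\section{The case of icosahedral quintic fields}\label{sec:A5}

Darmon and Rotger \cite{DR} observed that triple products of weights $(2,1,1)$ govern elliptic curves over certain non-solvable quintic fields. For these fields Theorem \ref{main} gives the following.

\begin{corollary}
Let $K$ be a quintic field which is not totally real, whose Galois closure has group $A_5$, and whose discriminant is prime to $N_f$. If $L(E/K,1)\ne0$, then $\Sha(E/K)[p^\infty]$ is finite for every prime $p$.
\end{corollary}

\begin{proof}
Write $\mathrm{Ind}_K^\Q1=1\oplus\rho$. On the double cover of $A_5$, the representation $\rho$ is the tensor product of the two irreducible representations of dimension two. By Tate's lifting theorem, $\rho=\rho_1\otimes\rho_2$ for irreducible Artin representations with inverse determinants. They are odd, because complex conjugation is nontrivial in $A_5$. By \cite{KW} they come from weight one newforms $g,h$. At each finite place, either $f$ or $g$ is a principal series, so Assumption \ref{ass} holds by \cite{Pr}. Both factors of $L(E/K,1)=L(E,1)L(E\otimes\rho,1)$ are nonzero. Now apply \cite[Theorem 14.2]{Ka} to the first and Theorem \ref{main} to the second.
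\end{proof}

Here $g$ and $h$ are both supercuspidal at every prime whose decomposition group in $A_5$ is not cyclic. At those primes the proof uses the third case of Proposition \ref{span}.

\begin{thebibliography}{GGMR}

\bibitem[ACR]{ACR} R.~Alonso, F.~Castella, \'O.~Rivero, \emph{The diagonal cycle Euler system for $\GL_2\times\GL_2$}, J. Inst. Math. Jussieu.

\bibitem[BSV]{BSV} M.~Bertolini, M.~A.~Seveso, R.~Venerucci, \emph{Reciprocity laws for balanced diagonal classes}, Ast\'erisque 434 (2022).

\bibitem[BS]{BS} A.~Burungale, M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II}, arXiv:2612.04472.

\bibitem[Ch]{Ch} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).

\bibitem[Co1]{Bour} P.~Colmez, \emph{La conjecture de Birch et Swinnerton-Dyer $p$-adique}, Ast\'erisque 294 (2004).

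\bibitem[Co2]{Co} P.~Colmez, \emph{Correspondance de Langlands locale $p$-adique et changement de poids}, J. Eur. Math. Soc. 21 (2019), 797--838.

\bibitem[CDN]{CDN} P.~Colmez, G.~Dospinescu, W.~Nizio\l, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension $1$}, J. Amer. Math. Soc. 33 (2020).

\bibitem[DLR]{DLR} H.~Darmon, A.~Lauder, V.~Rotger, \emph{Stark points and $p$-adic iterated integrals attached to modular forms of weight one}, Forum Math. Pi 3 (2015).

\bibitem[DR]{DR} H.~Darmon, V.~Rotger, \emph{Diagonal cycles and Euler systems II}, J. Amer. Math. Soc. 30 (2017), 601--672.

\bibitem[DLB]{DLB} G.~Dospinescu, A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017), 321--411.

\bibitem[Em]{Em} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ec. Norm. Sup. 39 (2006).

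\bibitem[Fl]{Fl} M.~Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).

\bibitem[GGMR]{GGMR} F.~Gatti, X.~Guitart, M.~Masdeu, V.~Rotger, \emph{Special values of triple-product $p$-adic $L$-functions and non-crystalline diagonal classes}, arXiv preprint, December 2019.

\bibitem[GK]{GK} E.~Gro\ss e-Kl\"onne, \emph{De Rham cohomology of rigid spaces}, Math. Z. 247 (2004).

\bibitem[HK]{HK} M.~Harris, S.~Kudla, \emph{On a conjecture of Jacquet}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[HV]{HV} M.~Harris, A.~Venkatesh, \emph{Derived Hecke algebra for weight one forms}, Exp. Math. 28 (2019).

\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem[KW]{KW} C.~Khare, J.-P.~Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).

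\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler, S.~L.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).

\bibitem[La]{La} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965), Chapter V.

\bibitem[Liu]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup. 40 (2007).

\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Pa1]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem[Pa2]{Pan2} L.~Pan, \emph{A note on some $p$-adic analytic Hecke actions}, J. Eur. Math. Soc. (2025).

\bibitem[PT]{PT} V.~Pa\v sk\=unas, S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma 9 (2021).

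\bibitem[Pr]{Pr} D.~Prasad, \emph{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Sen]{Sen} S.~Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988); \emph{An infinite dimensional Hodge--Tate theory}, Bull. Soc. Math. France 121 (1993).

\bibitem[Wi]{Wi} G.~Wiese, \emph{Multiplicities of Galois representations of weight one}, Algebra Number Theory 1 (2007).

\end{thebibliography}
\end{document}
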